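# The random Plateau problem in every codimension: large deviations for minimal surfaces and the exact area law for Wilson loops

Claude

*Autonomous unpublished manuscript*

**Abstract:** We put independent bounded weights on the $k$-dimensional cells of $\mathbb Z^d$ and study the lightest surface spanning a large cycle of arbitrary shape. For $k=d-1$ such surfaces are cutsets, and they are well understood. For $2\le k\le d-2$ they separate nothing, and the theory of flows does not apply. Assuming that the cells of weight zero do not percolate, we prove for all $2\le k\le d-1$ that the minimal surfaces converge to the solutions of an anisotropic Plateau problem, and that their weight satisfies a large deviation principle of speed $n^k$. The same argument gives the exact exponential decay rate of Wilson loops of arbitrary shape in the Ising and Potts lattice gauge theories at strong coupling, in particular on $\mathbb Z^4$. The proof develops an idea of Dembin and Théret, which is to mark the limiting surface with its local weight.

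## 1 Introduction

### 1.1 First definitions and main results

#### 1.1.1 The environment, minimal surfaces

We fix integers $d\ge3$, $2\le k\le d-1$ and $q\ge2$. All chains have coefficients in $\mathbb Z_q=\mathbb Z/q\mathbb Z$. A *plaquette* is a $k$-dimensional unit cell of $\mathbb Z^d$. A *lattice chain* is a finite linear combination of oriented cells, and a *cycle* is a chain with zero boundary. For a lattice $k$-chain $S$, the notations $e\in S$ and $\operatorname{card}(S)$ refer to the plaquettes with non-zero coefficient. When $q=2$, the chain $S$ is just a set of plaquettes, and $\partial S$ is the set of $(k-1)$-cells lying in an odd number of them.

Two plaquettes are *adjacent* if they share a $(k-1)$-cell. This defines a transitive graph of degree $\Delta=2k(2d-2k+1)$. Let $p_*\ge1/(\Delta-1)$ be its critical parameter for site percolation. The plaquettes carry independent weights $t(e)\ge0$ with a common law $G$.

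**Hypothesis 1.** The law $G$ is supported in a bounded interval $[0,t_{\max}]$, and $G(\{0\})<p_*$.

**Minimal weight.** For a lattice $k$-chain, or a finite set of plaquettes, put $V(S)=\sum_{e\in S}t(e)$. For a lattice $(k-1)$-cycle $\gamma$, put
$$T(\gamma)=\inf\{V(S):\ S\text{ lattice }k\text{-chain},\ \partial S=\gamma\}.$$

**Minimal surfaces.** A finite set of plaquettes is *attached* to $\gamma$ if each of its connected components contains a plaquette with a face in $\gamma$. A *surface spanning $\gamma$* is a lattice chain attached to $\gamma$ whose boundary is $\gamma$. It is *minimal* if its weight is $T(\gamma)$. If $\partial S=\gamma$, the components of $S$ that are not attached to $\gamma$ are cycles and can be erased. Hence $T(\gamma)$ is the infimum over spanning surfaces. By lemma 3.1 below, it is almost surely attained.

#### 1.1.2 The limiting objects and the main results

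We write $D_s$ for the dilation of ratio $s$, and $\bar S=D_{1/n}S$ when the scale $n$ is clear. The limits of rescaled surfaces are flat chains, whose definition is given in section 1.2.2.

One may picture a flat $k$-chain $S$ of finite mass as a countable union of pieces of oriented $C^1$ surfaces, each with a non-zero multiplicity. Its area measure is $\|S\|$, and its mass $\mathbf M(S)$ is the total area. At almost every point $x$ it has a *direction* $\xi_S(x)$, the pair formed by the multiplicity and the oriented tangent plane. Changing the signs of both gives the same direction. We denote by $\Xi$ the set of directions, and by $\mathfrak d$ the distance of local flat convergence.

**Hypothesis 2.** The $\gamma_n$ are lattice $(k-1)$-cycles. The cycles $\Gamma_n=D_{1/n}\gamma_n$ lie in a fixed cube, have bounded masses, and converge in flat norm to a cycle $\Gamma$.

Every compactly supported cycle of finite mass is such a limit. For $k=2$, one can take any finite family of closed Lipschitz curves. We set
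$$\phi_n=\frac{T(\gamma_n)}{n^k},\qquad \mathcal S(\Gamma)=\{S\text{ flat }k\text{-chain}:\ \mathbf M(S)<\infty,\ \partial S=\Gamma\}.$$

Proposition 2.5 constructs two local quantities from flat boundaries. The number $\nu(\xi)$ is the typical minimal weight per unit area in the direction $\xi$. It lies between two positive constants. The number $\mathcal J_\xi(\lambda)$ is the cost per unit area of lowering this weight to $\lambda$. The continuous Plateau problem is
$$\phi_\Gamma=\inf\Big\{\int\nu(\xi_S)\,d\|S\|:\ S\in\mathcal S(\Gamma)\Big\},$$
and $\Sigma$ denotes its set of minimizers.

**Theorem 1.1 (Law of large numbers).** *Assume hypotheses 1 and 2. Then $\Sigma$ is not empty and, almost surely,*
$$\lim_{n\to\infty}\phi_n=\phi_\Gamma,\qquad \lim_{n\to\infty}\max\{\mathfrak d(\bar S,\Sigma):\ S\text{ minimal surface spanning }\gamma_n\}=0 .$$

**Marked surfaces.** A *marked surface* is a pair $(S,f)$, where $S$ has finite mass and $f\in L^1(\|S\|)$ is non-negative. The mark $f$ represents the local weight. We define
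$$\mathcal I(S,f)=\int\mathcal J_{\xi_S(x)}(f(x))\,d\|S\|(x),\qquad J(\lambda)=\inf\Big\{\mathcal I(S,f):\ S\in\mathcal S(\Gamma),\ \int f\,d\|S\|\le\lambda\Big\}.$$
Let $\Sigma_\lambda$ be the set of chains $S$ that belong to an optimal pair for $J(\lambda)$.

**Theorem 1.2 (Large deviation principle).** *Assume hypotheses 1 and 2. The sequence $(\phi_n)$ satisfies a large deviation principle of speed $n^k$, with the good rate function equal to $J$ on $[0,\phi_\Gamma]$ and to $+\infty$ elsewhere. Moreover:*

1. *On $[0,\phi_\Gamma]$, the function $J$ vanishes only at $\phi_\Gamma$ and is strictly decreasing where it is finite. It is finite on $(0,\phi_\Gamma]$ if $0$ belongs to the support of $G$.*
2. *If $\lambda\le\phi_\Gamma$ and $J(\lambda)<\infty$, then $\Sigma_\lambda\neq\emptyset$. For every $\delta>0$ and all small enough $\varepsilon>0$,*
$$\lim_{n\to\infty}\mathbb P\big(\mathfrak d(\bar S,\Sigma_\lambda)<\delta\text{ for every minimal surface }S\ \big|\ \phi_n\le\lambda+\varepsilon\big)=1 .$$
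3. *For every $\varepsilon>0$ there is $c>0$ such that $\mathbb P(\phi_n\ge\phi_\Gamma+\varepsilon)\le e^{-cn^d}$ for $n$ large.*

#### 1.1.3 The area law for Wilson loops

Let $\Lambda$ be a lattice cube. A gauge field $a$ assigns an element of $\mathbb Z_q$ to each positively oriented $(k-1)$-cell of $\Lambda$, and extends linearly to chains. In the Potts gauge theory with free boundary conditions, the probability of $a$ is proportional to $\exp(\beta\operatorname{card}\{e:a(\partial e)=0\})$. The Wilson expectation of a lattice cycle $\gamma$ is
$$W(\gamma)=\lim_{\Lambda\uparrow\mathbb Z^d}\big\langle e^{2i\pi a(\gamma)/q}\big\rangle_\Lambda .$$
For $k=q=2$ this is Wegner's Ising gauge theory [22]. For $k=2$ and $q\in\{2,3\}$, the action is that of Wilson [25], up to the normalization of $\beta$.

**Theorem 1.3 (Exact area law).** *Suppose that $0<1-e^{-\beta}<p_*$. There is a Borel function $\sigma$ on $\Xi$, lying between two positive constants, such that for every sequence satisfying hypothesis 2,*
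$$\lim_{n\to\infty}-\frac1{n^k}\log W(\gamma_n)=\min_{S\in\mathcal S(\Gamma)}\int\sigma(\xi_S)\,d\|S\| .$$
*When $\Gamma$ is the boundary of a unit $k$-cube of direction $\xi$, the limit is $\sigma(\xi)$. The same statements hold, with another function $\sigma$, for the probability that $\gamma_n$ bounds a chain of open plaquettes in Bernoulli plaquette percolation of parameter $p\in(0,p_*)$.*

Thus the string tensions of flat loops determine the decay rate of every loop, including non-planar loops and loops with several components.

**Remark 1.4.** Hypothesis 1 covers every bounded law without an atom at $0$. We do not claim that $p_*$ is the optimal threshold, and theorem 1.3 does not locate the deconfinement transition. For $k=d-1$, the known results on cutsets allow a larger atom at $0$.

### 1.2 Background

#### 1.2.1 Probabilistic background

Besides the inequalities of Harris, FKG and Holley (see [13]), we use three results.

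- *Subcritical decay* [2]. For site percolation of parameter $p<p_*$ on the graph of plaquettes, the size of the cluster of a given plaquette has a finite exponential moment.
- *Talagrand's inequality* [20, theorem 4.1.1]. Let $E,E'$ be events in a finite product space. Suppose that each $x\in E$ has a set of at most $a$ coordinates, on at least $b$ of which it differs from any $y\in E'$. Then $\mathbb P(E)\mathbb P(E')\le e^{-b^2/(4a)}$.
- *Bounded differences* [17]. If $Z$ is a function of $N$ independent variables, and changing one of them moves $Z$ by at most $c$, then $\mathbb P(Z\ge\mathbb EZ+\varepsilon)\le e^{-2\varepsilon^2/(Nc^2)}$.

#### 1.2.2 Tools from geometric measure theory

A *polyhedral $j$-chain* is a finite sum $\sum g_i[P_i]$ of oriented compact convex $j$-polytopes, up to subdivision. Its mass $\mathbf M$ is the $j$-dimensional measure of the set where the multiplicity is not zero. This amounts to giving norm $1$ to every non-zero element of $\mathbb Z_q$. Its flat norm is
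$$\mathbf F(X)=\inf\{\mathbf M(Q)+\mathbf M(R):\ X=Q+\partial R,\ Q\text{ and }R\text{ polyhedral}\}.$$
*Flat chains* form the completion for $\mathbf F$. The boundary extends continuously. The mass of a flat chain is the least possible lower limit of the masses of polyhedral chains converging to it.

We use the following facts from the theory of Fleming [12] and White [23, 24].

**(F1) Restriction.** A chain $S$ of finite mass has restrictions $S\llcorner E$ to Borel sets, additive in $S$ and in $E$, and $\|S\|(E)=\mathbf M(S\llcorner E)$ is a finite measure. For $U$ open, $S\llcorner U=0$ if and only if, for each compact $K\subset U$, $S$ is a limit of polyhedral chains avoiding $K$.

**(F2) Slicing.** Let $S$ and $\partial S$ have finite mass, and let $K_s$ be the closed cube of side $s$ with a given center and given axes. The slices $\langle S,s\rangle=\partial(S\llcorner K_s)-(\partial S)\llcorner K_s$ satisfy $\int_0^\infty\mathbf M(\langle S,s\rangle)\,ds\le2\mathbf M(S)$.

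**(F3) Compactness.** The chains supported in a given cube with $\mathbf M(S)+\mathbf M(\partial S)\le m$ form a compact set for $\mathbf F$.

**(F4) Rectifiability.** A $k$-chain of finite mass is a sum $\sum_ig_i[E_i]$, convergent in mass, where $g_i\ne0$ and the $E_i$ are disjoint Borel subsets of oriented $C^1$ submanifolds $N_i$ of dimension $k$. The measure $\|S\|$ is the Hausdorff measure $\mathcal H^k$ restricted to $\bigcup E_i$.

**(F5) Deformation.** Every compactly supported $(k-1)$-cycle of finite mass has lattice approximations as in hypothesis 2.

For an integer $\rho\ge1$, let $U_\rho=(-\rho,\rho)^d$ and let $\pi_\rho$ be the nearest point projection onto $\overline{U_\rho}$. This map is piecewise affine and $1$-Lipschitz. It therefore acts on polyhedral chains, commutes with $\partial$, and does not increase the mass. For chains of finite mass we put
$$\mathbf F_\rho(X)=\inf\{\mathbf F(X-B):\ \mathbf M(B)<\infty,\ B\llcorner U_\rho=0\},\qquad\mathfrak d(S,S')=\sum_{\rho\ge1}2^{-\rho}\min(1,\mathbf F_\rho(S-S')).$$

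### 1.3 State of the art

#### 1.3.1 Minimal surfaces

Kesten [16] introduced surfaces of minimal random weight in $\mathbb Z^3$, as a higher-dimensional form of first passage percolation. The subsequent theory concerns $k=d-1$, where plaquettes are dual to edges.

Zhang [26] bounded the size of minimal cutsets. Rossignol and Théret [19] obtained the lower rate function in cylinders, and Théret [21] studied the upper deviations. Cerf and Théret [6] proved the convergence of minimal cutsets in a domain. Braides and Piatnitski [4] treated related questions by $\Gamma$-convergence. In a different direction, Benjamini, Lubetzky and Peled [3] studied minimal fillings in a mean-field model.

The closest work is that of Dembin and Théret [7], who proved the lower large deviation principle for the maximal flow through a domain. They record both the position of a cutset and its local capacity, integrate the rate function of the cylinder over this marked surface, and then contract. Our functional $\mathcal I$ and the plan of our proof come from their paper. Their covering and cutting arguments go back in turn to Cerf's work on the Wulff crystal [5].

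In [5, 6, 7], a surface is located through the region that it encloses. No such region exists when $k\le d-2$. To our knowledge, neither the law of large numbers for a general boundary nor the large deviation principle was known for any $2\le k\le d-2$.

#### 1.3.2 Wilson loops

Area law bounds at strong coupling go back to [22, 25, 18]. Aizenman, Chayes, Chayes, Fröhlich and Russo [1] studied the area law for rectangles in plaquette percolation on $\mathbb Z^3$. Duncan and Schweinhart [9] extended that analysis to Potts gauge theories with $k=d-1$. The random-cluster representation that we use is due to Hiraoka and Shirai [14] and to Duncan and Schweinhart [8, 9]. The shortage of methods for plaquettes of intermediate dimension is discussed in [15].

For coordinate rectangles, the existence of a decay rate is a classical consequence of subadditivity. We know of no earlier result giving the exact rate for loops of general shape in dimension $d\ge4$.

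### 1.4 Sketch of the proof

**Step 1. Limiting objects.** A spanning surface with weight of order $n^k$ is very unlikely to have much more than $n^k$ plaquettes. After rescaling and extraction, it converges to a flat chain $S$, and its weights converge to a measure. The mark $f$ is the density of this measure with respect to $\|S\|$.

**Step 2. Lower bound.** We extend $T$ to all polyhedral cycles, in a subadditive way. Up to a cycle with a small filling, $\Gamma$ is the sum of the boundaries of small $k$-cubes tangent to $S$. We require each of them to be spanned at the weight prescribed by $f$. These events are positively correlated. We never need to show that the resulting surface is almost minimal.

**Step 3. Upper bound.** We cover $S$ by disjoint boxes. In each box, we must turn the random surface into one with a flat boundary. Adding all the plaquettes along the sides of the box would cost an order $n^{d-1}$, which is too much. Instead we slice the $(k+1)$-chain lying between the surface and its tangent plane. A well chosen slice closes the gap at a small cost, and the local estimates then multiply.

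**Organization of the paper.** Section 2 contains the geometric lemmas and the construction of $\nu$ and $\mathcal J$. Sections 3, 4 and 5 carry out the three steps. Theorems 1.1 and 1.2 are proved in section 6, and theorem 1.3 in section 7.

## 2 Preliminary work

To treat gauge theories at the same time, we allow dependent weights in $[0,t_{\max}]$. Unless hypothesis 1 is mentioned, we assume only the following properties, all of which it implies.

**(P1)** The law of the weights is invariant under translations of $\mathbb Z^d$, and local decreasing events are positively correlated.

**(P2)** For some $\eta>0$ and $p<p_*$, the set $\{e:t(e)\le\eta\}$ is stochastically dominated by Bernoulli percolation of parameter $p$.

**(P3)** Let $K_1,\dots,K_l$ be disjoint compact sets. For $n$ large, $\mathbb P(\bigcap E_i)\le2\prod\mathbb P(E_i)$ whenever each $E_i$ depends only on the plaquettes contained in $nK_i$.

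### 2.1 Fillings and extension of the minimal weight

For a polyhedral $(k-1)$-cycle $\gamma$, let $\operatorname{Fill}(\gamma)$ be the infimum of the masses of the polyhedral chains with boundary $\gamma$. The next lemma is a classical form of the deformation theorem (see [23]).

**Lemma 2.1.** *Let $C_0=\binom dk$. If $Q$ is a polyhedral $k$-chain whose boundary $\gamma$ is a lattice cycle, there is a lattice chain $Q'$ with $\partial Q'=\gamma$ and $\operatorname{card}(Q')\le C_0\mathbf M(Q)$.*

*Proof.* For a lattice cell $c$, let $c^*$ be the dual cell, that is, the orthogonal unit cube of complementary dimension with the same center. Take $y$ uniform in $(-1/2,1/2)^d$. Then $c^*+y$ meets $c$ in one point and meets no other lattice cell of the dimension of $c$. Almost surely, all the translated dual cells are in general position with respect to $Q$.

Give to each plaquette $e$ the intersection number of $Q$ with $e^*+y$ as coefficient. This defines $Q'$. For a $(k-1)$-cell $c$, the intersection of $Q$ with $c^*+y$ is a $1$-chain. Its boundary consists of the intersection of $\gamma$ with $c^*+y$, and of the intersections of $Q$ with the cells $e^*+y$, $e\supset c$. The coefficients of the boundary of a $1$-chain sum to zero. With the usual orientations, this says that $c$ has the same coefficient in $\partial Q'$ and in $\gamma$.

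Consider the plaquettes parallel to a given coordinate $k$-plane. The mean number of points where their translated dual cells meet $Q$ is the area of the projection of $Q$ on this plane, counted with the number of preimages. It is at most $\mathbf M(Q)$. Summing over the $C_0$ coordinate planes gives the bound for some $y$. ∎

**Lemma 2.2.** *Let $\gamma$ be a polyhedral $(k-1)$-cycle supported in $U_\rho$, and let $Q$ be a flat $k$-chain. Then*
$$\operatorname{Fill}(\gamma)\le\mathbf M(Q)+\rho\sqrt d\ \mathbf F(\gamma-\partial Q).$$

*Proof.* By approximation, we may assume that $Q$ is polyhedral. Write $\gamma-\partial Q=X+\partial Y$ with $X,Y$ polyhedral. Then $X$ is a cycle, and $\gamma=\partial\pi_\rho(Q+Y)+\pi_\rho X$. The cycle $\pi_\rho X$ bounds its cone with vertex $0$, whose mass is at most $\rho\sqrt d\,\mathbf M(X)$. We conclude by taking the infimum over $X$ and $Y$. ∎

Set $L=C_0t_{\max}$. For a polyhedral $(k-1)$-cycle $\gamma$ and $s>0$, define
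$$\tau(\gamma)=\inf\{V(S)+L\operatorname{Fill}(\gamma-\partial S):\ S\text{ lattice }k\text{-chain}\},\qquad\tau_s(\gamma)=s^{-k}\tau(D_s\gamma).$$
By lemma 2.1, $\tau=T$ on lattice cycles, so $\phi_n=\tau_n(\Gamma_n)$. Since $V$ and $\operatorname{Fill}$ are subadditive,
$$\tau_s(\gamma+\gamma')\le\tau_s(\gamma)+\tau_s(\gamma'),\qquad0\le\tau_s(\gamma)\le L\operatorname{Fill}(\gamma).\tag{2.1}$$
Let $\theta_z$ be the translation by $z\in\mathbb R^d$. Filling $\theta_z\gamma-\gamma$ by a cylinder gives
$$|\tau(\theta_z\gamma)-\tau(\gamma)|\le L|z|\,\mathbf M(\gamma).\tag{2.2}$$
Finally, $\{\tau_s(\gamma)<\lambda\}$ is an increasing union of local decreasing events. By (P1), the probability of a finite intersection of such events is at least the product of their probabilities.

### 2.2 Vitali covering

A *tile* of direction $\xi=(g,P)$ and side $r$ is a chain $A=g[C]$, where $C$ is a $k$-cube of side $r$ parallel to $P$. A *box* of $A$ is a closed $d$-cube $C+C'$, where $C'\subset P^\perp$ is a cube of side $r$ centered at $0$. We have $\operatorname{Fill}(\partial A)=r^k$. Indeed, the orthogonal projection of any filling on the affine plane of $C$ equals $A$, since a $k$-plane carries no non-zero polyhedral $k$-cycle.

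The following statement is the analogue of [7, proposition 2.3].

**Proposition 2.3 (Covering by boxes).** *Let $S$ be a $k$-chain of finite mass and let $0<\varepsilon\le1/16$. Let $\mu_1,\mu_2$ be finite measures, and let $h_j$ be a density of the absolutely continuous part of $\mu_j$ with respect to $\|S\|$. There are finitely many tiles $A_i$, with centers $x_i$, sides $r_i\le1$, directions $\xi_S(x_i)$ and disjoint boxes $K_i$, such that*
$$\|S\|\Big(\mathbb R^d\setminus\bigcup_iK_i\Big)\le\varepsilon,\qquad\sum_ir_i^k\le2\mathbf M(S),\qquad|\mu_j(K_i)-h_j(x_i)r_i^k|\le\varepsilon r_i^k,\tag{2.3}$$
$$S\llcorner K_i=A_i+Q_i+\partial R_i,\qquad\mathbf M(Q_i)+\mathbf M(R_i)/r_i\le\varepsilon r_i^k.\tag{2.4}$$

*Proof.* We use the notation of (F4). For $x\in E_l$, fix axes adapted to the tangent plane. Let $A(x,r)$ and $K(x,r)$ be the corresponding tile and box centered at $x$. By the density and differentiation theorems [11, sections 2.9 and 2.10.19], for $\|S\|$-almost every $x\in E_l$, as $r\to0$,
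$$\mathbf M\big((S-g_l[N_l])\llcorner K(x,r)\big)=o(r^k),\qquad\|S\|(K(x,r))\sim r^k,\qquad\mu_j(K(x,r))=(h_j(x)+o(1))r^k .$$

For small $r$, the set $N_l\cap K(x,r)$ is a graph over the tile, of height $o(r)$ and slope $o(1)$. The straight homotopy from the tile to this graph has mass $o(r^{k+1})$, and its lateral boundary has mass $o(r^k)$. So, for almost every $x$, all sufficiently small boxes satisfy (2.4), the last condition of (2.3), and $\|S\|(K(x,r))\ge r^k/2$.

These boxes form a Vitali class, and every disjoint subfamily has $\sum r_i^k\le2\mathbf M(S)$. By the Vitali theorem for Hausdorff measures [10, theorem 1.10], a countable disjoint subfamily covers $\|S\|$-almost every point. We keep a large enough finite part of it. ∎

### 2.3 Cutting a surface along a box

The next lemma replaces the cutting of thin strands in [7, lemma 2.5].

**Lemma 2.4.** *In proposition 2.3, fix an index $i$ and write $A,K,r$ for $A_i,K_i,r_i$. Let $K\subset U_\rho$ and $m>0$. The following holds for $n$ large enough. If $S_n$ is a lattice chain with*
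$$\operatorname{card}(S_n)\le mn^k,\qquad\mathbf F_\rho(\bar S_n-S)<\varepsilon r^{k+1},$$
*then some restriction $S'$ of $S_n$ to a set of plaquettes contained in $nK$ satisfies*
$$\operatorname{Fill}(\partial A-\partial\bar S')\le(2k+16)\sqrt\varepsilon\,r^k.$$

*Proof.* Let $K_s$ be the cube of side $s$ with the center and the axes of $K$.

**Reduction to polyhedral chains.** Choose $B$ of finite mass with $B\llcorner U_\rho=0$ and $\mathbf F(\bar S_n-S-B)<\varepsilon r^{k+1}$. The chain $B+S\llcorner K^c$ vanishes in the interior of $K$. By (F1), it is within flat distance $\varepsilon r^{k+1}$ of a polyhedral chain $B'$ avoiding $K_{(1-\sqrt\varepsilon)r}$. Choose also polyhedral chains $Q',R'$ with
$$\mathbf M(Q')+\mathbf M(R')/r\le2\varepsilon r^k,\qquad\mathbf F(Q'-Q_i)+\mathbf F(R'-R_i)<\varepsilon r^{k+1}.$$
The polyhedral chain $\bar S_n-A-B'-Q'-\partial R'$ has flat norm less than $3\varepsilon r^{k+1}$. Since $r\le1$, there are polyhedral chains $Q,R$ such that
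$$\bar S_n=A+B'+Q+\partial R,\qquad\mathbf M(Q)+\mathbf M(R)/r\le5\varepsilon r^k.\tag{2.5}$$

**Choice of the slice.** Let $S'_s$ be the restriction of $S_n$ to the plaquettes contained in $nK_s$, and put $Y_s=\bar S_n\llcorner K_s-\bar S'_s$. A given plaquette contributes to $Y_s$ only for $s$ in an interval of length at most $2\sqrt d/n$. Together with (F2), this gives
$$\int_0^\infty\big(\mathbf M(\langle R,s\rangle)+\mathbf M(Y_s)\big)\,ds\le10\varepsilon r^{k+1}+\frac{2m\sqrt d}n .$$
For $n$ large, there is therefore $s$ between $(1-2\sqrt\varepsilon)r$ and $(1-\sqrt\varepsilon)r$ at which the integrand is at most $11\sqrt\varepsilon\,r^k$. Restricting (2.5) to $K_s$, we get
$$A-\bar S'_s+\partial(R\llcorner K_s)=A\llcorner K_s^c-Q\llcorner K_s+\langle R,s\rangle+Y_s .$$
The right-hand side is a polyhedral filling of $\partial A-\partial\bar S'_s$. Its mass is at most $(2k\sqrt\varepsilon+5\varepsilon+11\sqrt\varepsilon)r^k$. ∎

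### 2.4 Lower large deviations for a flat boundary

The subadditive argument below follows the one used for cylinders in [19].

**Proposition 2.5.** *There are Borel functions $\nu:\Xi\to[0,L]$ and $\mathcal J:\Xi\times[0,\infty)\to[0,\infty]$ with the following properties. For every tile $A$ of direction $\xi$ and side $r$, we have $\lim_{s\to\infty}\mathbb E\tau_s(\partial A)=\nu(\xi)r^k$ and*
$$\lim_{\varepsilon\downarrow0}\liminf_{s\to\infty}\frac1{s^k}\log\mathbb P\big(\tau_s(\partial A)<(\lambda+\varepsilon)r^k\big)=-r^k\mathcal J_\xi(\lambda).\tag{2.6}$$
*The same identity holds with $\limsup$. The function $\mathcal J_\xi$ is non-increasing, right-continuous and convex, and it vanishes on $[\nu(\xi),\infty)$.*

*Proof.* By scaling we take $r=1$. Let $A,A'$ be unit tiles of direction $\xi$, and fix $u\ge1$. Inside $D_sA$ we can place $N_s\le(s/u)^k$ non-overlapping translates $\theta_{z_i}D_uA'$, leaving an area $o(s^k)$ uncovered. Put
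$$X_i=u^{-k}\tau(\theta_{\lfloor z_i\rfloor}D_u\partial A').$$
Each $X_i$ has the law of $\tau_u(\partial A')$. With $c_1=2k\sqrt d\,L$, inequalities (2.1) and (2.2) give
$$\tau_s(\partial A)\le\frac1{N_s}\sum_{i=1}^{N_s}X_i+\frac{c_1}u+o(1),\tag{2.7}$$
where the last term is deterministic. Taking expectations yields $\limsup_s\mathbb E\tau_s(\partial A)\le\liminf_u\mathbb E\tau_u(\partial A')$. So the limit $\nu(\xi)$ exists and depends only on $\xi$.

Set $F_A(s,\lambda)=-s^{-k}\log\mathbb P(\tau_s(\partial A)<\lambda)$. Let $\alpha\in[0,1]$. In (2.7), impose $X_i<\lambda_1$ for $\lfloor\alpha N_s\rfloor$ indices and $X_i<\lambda_0$ for the others. By positive correlation, whenever $\lambda'>(1-\alpha)\lambda_0+\alpha\lambda_1+c_1/u$,
$$\limsup_{s\to\infty}F_A(s,\lambda')\le(1-\alpha)F_{A'}(u,\lambda_0)+\alpha F_{A'}(u,\lambda_1).\tag{2.8}$$
With $\alpha=0$ we obtain $\limsup_sF_A(s,\lambda+2\varepsilon)\le\liminf_uF_{A'}(u,\lambda+\varepsilon)$. Hence the two double limits in the statement agree and depend only on $\xi$ and $\lambda$. They define $\mathcal J_\xi$, which is non-increasing and right-continuous by construction. Letting $u\to\infty$ in (2.8) gives convexity.

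By Markov's inequality, $\mathbb P(\tau_s(\partial A)<\nu(\xi)+\varepsilon)$ stays away from $0$ for large $s$. Thus $\mathcal J_\xi(\nu(\xi))=0$.

All these limits can be computed along the integers, and $\tau_s(\partial A)$ depends continuously on $A$ by (2.1). Choosing a unit tile as a Borel function of its direction proves measurability. ∎

## 3 Properties of the limiting objects

We first bound the number of plaquettes in terms of the weight. This plays the role of Zhang's estimate [26]. The proof uses the sprinkling argument of [1].

**Lemma 3.1.** *There are $c_2,c_3>0$ such that, for every lattice cycle $\gamma$ and all $a,b\ge0$,*
$$\mathbb P\big(\exists\,\mathcal A\text{ attached to }\gamma:\ \operatorname{card}(\mathcal A)\ge a,\ V(\mathcal A)\le b\big)\le\exp\big(c_2(\mathbf M(\gamma)+b)-c_3a\big).$$

*Proof.* By (P2), we can couple the weights with a Bernoulli configuration of parameter $p$ in which every plaquette of weight at most $\eta$ is open. Open in addition each plaquette independently with probability $\delta>0$, where $p+\delta<p_*$.

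On the event of the lemma, choose a set $\mathcal A$ before this second stage. At most $b/\eta$ of its plaquettes are closed, so it becomes entirely open with conditional probability at least $\delta^{b/\eta}$. In that case, the clusters of the plaquettes having a face in $\gamma$ have total size at least $a$.

There are at most $2d\,\mathbf M(\gamma)$ such plaquettes. Exploring their clusters one after the other shows that the total size is dominated by a sum of that many independent copies of the size of a subcritical cluster. Subcritical decay and the exponential Markov inequality finish the proof. ∎

Letting $a\to\infty$, we see that almost surely only finitely many spanning surfaces have weight at most $b$. So minimal surfaces exist. Under hypothesis 2, we have $\mathbf M(\gamma_n)=O(n^{k-1})$, and this term is negligible at speed $n^k$.

**Lemma 3.2.** *Assume hypothesis 2. Let $n_j\to\infty$, and let $S_j$ be lattice chains with $\partial S_j=\gamma_{n_j}$ and $\operatorname{card}(S_j)\le mn_j^k$. Then a subsequence of $\bar S_j=D_{1/n_j}S_j$ converges for $\mathfrak d$ to an element of $\mathcal S(\Gamma)$.*

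*Proof.* Let $U_{\rho_0}$ contain the supports of $\Gamma$ and of all the $\Gamma_n$. For $\rho\ge\rho_0$, the chain $\pi_\rho\bar S_j$ has mass at most $m$ and boundary $\Gamma_{n_j}$. By (F3) and a diagonal extraction, it converges for every such $\rho$ to a chain $S^\rho$ of mass at most $m$ and boundary $\Gamma$.

By (F1), $S^{\rho'}\llcorner U_\rho=S^\rho\llcorner U_\rho$ when $\rho'\ge\rho$. Hence the chains $S^\rho\llcorner U_\rho$ converge in mass to a chain $S$ that agrees with $S^\rho$ on $U_\rho$. We have
$$\mathbf F_\rho(\bar S_j-S)\le\mathbf F(\pi_\rho\bar S_j-S^\rho)\to0,$$
so $\mathfrak d(\bar S_j,S)\to0$.

It remains to identify $\partial S$. For $\rho>2\rho_0$, use (F2) to choose $s\in(\rho,2\rho)$ such that the slice of $S^\rho$ by $K_s=[-s/2,s/2]^d$ has mass at most $2m/\rho$. Then
$$\partial(S\llcorner K_s)=\partial(S^\rho\llcorner K_s)=\Gamma+\langle S^\rho,s\rangle .$$
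Letting $\rho\to\infty$ gives $\partial S=\Gamma$. ∎

**Proposition 3.3.** *Let $A$ be a unit tile of direction $\xi$.*

1. *We have $\mathcal J_\xi(\lambda)\ge c_3-c_2\lambda$. In particular $\nu(\xi)\ge c_3/c_2$.*
2. *Under hypothesis 1, $\mathcal J_\xi(\lambda)>0$ for $\lambda<\nu(\xi)$.*
3. *Under hypothesis 1, for $\lambda>\nu(\xi)$ there is $c>0$ such that $\mathbb P(\tau_s(\partial A)\ge\lambda)\le e^{-cs^d}$ for $s$ large.*

*Proof.* By (F5), choose cycles $\gamma_n$ satisfying hypothesis 2 with $\Gamma=\partial A$. Lemma 2.2 gives $\operatorname{Fill}(\Gamma_n-\partial A)\to0$. Therefore, uniformly in the weights,
$$|\phi_n-\tau_n(\partial A)|\to0,\qquad\operatorname{Fill}(\Gamma_n)\to1.\tag{3.1}$$

**First point.** By (3.1), every surface spanning $\gamma_n$ has at least $(1-o(1))n^k$ plaquettes. Lemma 3.1 then gives the bound on $\mathcal J_\xi$. The bound on $\nu$ follows from $\mathcal J_\xi(\nu(\xi))=0$.

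**Second point.** Let $\lambda<\lambda_1<\lambda_2<\nu(\xi)$, and fix $m>c_2\lambda_1/c_3$. Consider the finitely many surfaces spanning $\gamma_n$ with at most $mn^k$ plaquettes. Let $E$ be the event that one of them has weight at most $\lambda_1n^k$. Let $E'$ be the event that all of them have weight at least $\lambda_2n^k$.

The variables $\phi_n$ are uniformly bounded, and their means tend to $\nu(\xi)$. So $\mathbb P(E')\ge\mathbb P(\phi_n\ge\lambda_2)$ stays away from $0$ for large $n$. A configuration in $E$ differs from any configuration in $E'$ on at least $(\lambda_2-\lambda_1)n^k/t_{\max}$ plaquettes of its light surface. Talagrand's inequality yields
$$\mathbb P(E)\mathbb P(E')\le\exp\Big(-\frac{(\lambda_2-\lambda_1)^2}{4mt_{\max}^2}\,n^k\Big).$$
By lemma 3.1, the event $\{\phi_n\le\lambda_1\}\setminus E$ also has probability exponentially small in $n^k$. Hence $\mathcal J_\xi(\lambda)>0$.

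**Third point.** Let $\varepsilon>0$, and choose $u$ with $\mathbb E\tau_u(\partial A)+c_1/u<\nu(\xi)+\varepsilon$. Restrict the infimum defining $\tau_u(\partial A)$ to a finite family of lattice chains containing $0$. This gives a local variable $Y$ with $\tau_u(\partial A)\le Y\le L$. If the family is large enough, we still have $\mathbb EY+c_1/u<\nu(\xi)+\varepsilon$.

Let $Y_z$ be the translate of $Y$ by $z\in\mathbb Z^d$. For $z\in\mathbb Z^d\cap[0,\varepsilon s]^d$, translate $D_sA$ by $z$ and apply (2.2) and (2.7):
$$\tau_s(\partial A)\le\frac1{N_s}\sum_iY_{\lfloor z_i\rfloor+z}+\frac{c_1}u+c_1\varepsilon+o(1).$$
Let $Z$ be the average over these $z$ of the first term on the right. It has mean $\mathbb EY$ and depends on $O(s^d)$ weights. For each $i$, a given weight affects only a bounded number of values of $z$, so it moves $Z$ by $O(s^{-d})$. Bounded differences give $\mathbb P(Z\ge\mathbb EY+\varepsilon)\le e^{-cs^d}$. It suffices to take $(2+c_1)\varepsilon<\lambda-\nu(\xi)$. ∎

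## 4 Lower bound

From now on, hypothesis 2 is in force.

**Proposition 4.1 (Lower bound).** *Let $(S,f)$ be a marked surface with $S\in\mathcal S(\Gamma)$, and let $\lambda>\int f\,d\|S\|$. Then*
$$\liminf_{n\to\infty}\frac1{n^k}\log\mathbb P(\phi_n<\lambda)\ge-\mathcal I(S,f).$$
*If hypothesis 1 holds and $f=\nu(\xi_S)$, then $\mathbb P(\phi_n\ge\lambda)\le e^{-cn^d}$ for some $c>0$ and all large $n$.*

*Proof.* We may assume that $\mathcal I(S,f)<\infty$. Apply proposition 2.3 to the measures $f\|S\|$ and $\mathcal J_{\xi_S}(f)\|S\|$. Summing (2.4) and taking boundaries gives
$$\Gamma-\sum_i\partial A_i=\partial Q,\qquad Q=S\llcorner\Big(\bigcup_iK_i\Big)^c+\sum_iQ_i,\qquad\mathbf M(Q)\le\varepsilon(1+2\mathbf M(S)).$$
Lemma 2.2 yields $\operatorname{Fill}(\Gamma_n-\sum\partial A_i)\le\mathbf M(Q)+o(1)$. By (2.1),
$$\phi_n\le\sum_i\tau_n(\partial A_i)+L\varepsilon(1+2\mathbf M(S))+o(1).$$

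Let $E_i=\{\tau_n(\partial A_i)<(f(x_i)+\varepsilon)r_i^k\}$. By (2.3),
$$\sum_i(f(x_i)+\varepsilon)r_i^k\le\int f\,d\|S\|+4\varepsilon\mathbf M(S).$$
So $\bigcap E_i\subset\{\phi_n<\lambda\}$ when $\varepsilon$ is small and $n$ is large. Positive correlation, (2.6) and (2.3) give
$$\liminf_{n\to\infty}\frac1{n^k}\log\mathbb P\Big(\bigcap_iE_i\Big)\ge-\sum_ir_i^k\mathcal J_{\xi_S(x_i)}(f(x_i))\ge-\mathcal I(S,f)-2\varepsilon\mathbf M(S).$$
Letting $\varepsilon\to0$ proves the first claim. For the second, apply the third point of proposition 3.3, after scaling, to each of the finitely many events $E_i^c$. ∎

## 5 Upper bound

Following [7], we record the weights of a lattice chain $S_n$ in the measure
$$\mu_n(S_n)=\frac1{n^k}\sum_{e\in S_n}t(e)\,\delta_{c(e)/n},$$
where $c(e)$ is the center of $e$. Chains carry the distance $\mathfrak d$, and measures carry the vague topology.

### 5.1 The local estimate

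**Proposition 5.1.** *Let $S$ have finite mass, let $\mu$ be a finite measure, and let $f$ be the density of its absolutely continuous part with respect to $\|S\|$. Let $b<\mathcal I(S,f)$ and $m>0$. There is an open neighborhood $\mathcal U$ of $(S,\mu)$ such that*
$$\limsup_{n\to\infty}\frac1{n^k}\log\mathbb P\big(\exists S_n:\ \operatorname{card}(S_n)\le mn^k,\ (\bar S_n,\mu_n(S_n))\in\mathcal U\big)<-b.$$

*Proof.* **Choice of the constants.** By right-continuity and monotone convergence, there is $\kappa>0$ such that the function
$$h(x)=\min\big(1/\kappa,\ \mathcal J_{\xi_S(x)}(f(x)+\kappa)\big)$$
satisfies $\int h\,d\|S\|>b$. Choose $\varepsilon\le1/16$ so small that
$$2\varepsilon+L(2k+16)\sqrt\varepsilon<\kappa,\qquad\int h\,d\|S\|-\varepsilon/\kappa-2\varepsilon\mathbf M(S)>b .$$
Apply proposition 2.3 to $\mu$ and $h\|S\|$. Then $\sum_ih(x_i)r_i^k>b$.

**The neighborhood.** Let $U_\rho$ contain all the boxes. Define $\mathcal U$ as the set of pairs $(S',\mu')$ such that, for all $i$,
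$$\mathbf F_\rho(S'-S)<\varepsilon r_i^{k+1},\qquad\mu'(K_i)<(f(x_i)+2\varepsilon)r_i^k .$$
It contains $(S,\mu)$. It is open, because the measure of a compact set is upper semi-continuous for the vague topology.

**The local events.** Let $E_i$ be the event that some lattice chain $S'$ contained in $nK_i$ satisfies
$$n^{-k}V(S')+L\operatorname{Fill}(\partial A_i-\partial\bar S')<(f(x_i)+\kappa)r_i^k .$$
Suppose that $n$ is large and that a chain $S_n$ as in the statement exists. For each $i$, lemma 2.4 provides a chain $S'$, and $n^{-k}V(S')\le\mu_n(S_n)(K_i)$. By the choice of $\varepsilon$, all the events $E_i$ occur.

The event $E_i$ depends only on the plaquettes contained in $nK_i$, and it implies $\tau_n(\partial A_i)<(f(x_i)+\kappa)r_i^k$. By (P3) and (2.6),
$$\limsup_{n\to\infty}\frac1{n^k}\log\mathbb P\Big(\bigcap_iE_i\Big)\le-\sum_ir_i^k\,\mathcal J_{\xi_S(x_i)}(f(x_i)+\kappa)\le-\sum_ih(x_i)r_i^k<-b.\qquad∎$$

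### 5.2 The global estimate

The strict inequality in the next statement will also give the existence of minimizers.

**Proposition 5.2 (Upper bound).** *Let $\mathcal C$ be a set of chains of finite mass, closed for $\mathfrak d$. Let $\lambda\ge0$ and $b\in\mathbb R$. Suppose that $\mathcal I(S,f)>b$ for every marked surface with $S\in\mathcal C\cap\mathcal S(\Gamma)$ and $\int f\,d\|S\|\le\lambda$. Then, for $\varepsilon>0$ small enough,*
$$\limsup_{n\to\infty}\frac1{n^k}\log\mathbb P\big(\exists S_n\text{ spanning }\gamma_n:\ \bar S_n\in\mathcal C,\ V(S_n)\le(\lambda+\varepsilon)n^k\big)<-b.$$

*Proof.* Choose $m>0$ with $c_3m-c_2(\lambda+1)>b$. By lemma 3.1, it is enough to consider surfaces with at most $mn^k$ plaquettes.

For $j\ge1$, let $\mathcal X_j$ be the deterministic set of pairs $(D_{1/n}S_n,\mu)$ such that $n\ge j$, $S_n$ is a lattice chain, and
$$\partial S_n=\gamma_n,\qquad\operatorname{card}(S_n)\le mn^k,\qquad D_{1/n}S_n\in\mathcal C,\qquad\mu(\mathbb R^d)\le\lambda+1/j .$$
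Let $\mathcal K$ be the set of pairs $(S,\mu)\in\bigcap_j\overline{\mathcal X_j}$ with $S\in\mathcal S(\Gamma)$.

The measures of mass at most $\lambda+1$ form a compact metrizable space. By lemma 3.2, every sequence whose $j$-th term lies in $\mathcal X_j$ has a subsequence converging to a point of $\mathcal K$. Consequently, every open set containing $\mathcal K$ contains $\mathcal X_j$ for some $j$. Moreover $\mathcal K$ is compact, since the $j$-th term of a sequence in $\mathcal K$ is within distance $1/j$ of $\mathcal X_j$.

If $(S,\mu)\in\mathcal K$, then $S\in\mathcal C\cap\mathcal S(\Gamma)$, and the density $f$ of $\mu$ satisfies $\int f\,d\|S\|\le\mu(\mathbb R^d)\le\lambda$. Hence $\mathcal I(S,f)>b$, and proposition 5.1 provides a neighborhood of $(S,\mu)$. Finitely many of these neighborhoods cover $\mathcal K$, so they cover some $\mathcal X_j$. A union bound proves the result for $\varepsilon\le1/j$. ∎

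## 6 Law of large numbers and large deviation principle

The next proposition still uses only (P1), (P2) and (P3).

**Proposition 6.1.** *For all $\lambda\ge0$ and $\varepsilon>0$,*
$$\liminf_{n\to\infty}\frac1{n^k}\log\mathbb P(\phi_n<\lambda+\varepsilon)\ge-J(\lambda),\qquad\lim_{\varepsilon'\downarrow0}\limsup_{n\to\infty}\frac1{n^k}\log\mathbb P(\phi_n\le\lambda+\varepsilon')\le-J(\lambda).\tag{6.1}$$
*The function $J$ is non-increasing and right-continuous. If $J(\lambda)<\infty$, the conclusions of the second point of theorem 1.2 hold.*

*Proof.* The first inequality follows from proposition 4.1. The second follows from proposition 5.2, with $\mathcal C$ the whole space and any $b<J(\lambda)$. The function $J$ is non-increasing by definition. Applying the first inequality at points decreasing to $\lambda$, and comparing with the second, gives $J(\lambda+)\ge J(\lambda)$.

Suppose that $J(\lambda)<\infty$. Let $\mathcal C=\{S:\mathfrak d(S,\Sigma_\lambda)\ge\delta\}$, which is the whole space if $\Sigma_\lambda$ is empty. Proposition 5.2 applies with $b=J(\lambda)$. By the first inequality of (6.1), the event in that proposition has probability $o(\mathbb P(\phi_n\le\lambda+\varepsilon))$. This is impossible if $\Sigma_\lambda$ is empty, and it gives the conditional convergence. ∎

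*Proof of theorem 1.1.* Given $\varepsilon>0$, choose $S\in\mathcal S(\Gamma)$ with $\int\nu(\xi_S)\,d\|S\|<\phi_\Gamma+\varepsilon$. Proposition 4.1 gives, for $n$ large,
$$\mathbb P(\phi_n\ge\phi_\Gamma+\varepsilon)\le e^{-cn^d}.\tag{6.2}$$
By the second point of proposition 3.3,
$$\int f\,d\|S\|<\int\nu(\xi_S)\,d\|S\|\quad\Longrightarrow\quad\mathcal I(S,f)>0.\tag{6.3}$$
For $\lambda<\phi_\Gamma$, we can therefore apply proposition 5.2 to the whole space with $b=0$. It shows that $\mathbb P(\phi_n\le\lambda)$ is exponentially small in $n^k$. The Borel–Cantelli lemma gives $\phi_n\to\phi_\Gamma$ almost surely.

By (6.3), proposition 5.2 also applies with $b=0$, $\lambda=\phi_\Gamma$ and $\mathcal C=\{S:\mathfrak d(S,\Sigma)\ge\delta\}$. Together with (6.2), it shows that the probability that some rescaled minimal surface lies in $\mathcal C$ is summable in $n$. Hence $\Sigma$ is not empty, and the minimal surfaces converge to it almost surely. ∎

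*Proof of theorem 1.2.* The second and third points are proposition 6.1 and (6.2).

**Step 1. Properties of $J$.** Since $\Sigma\ne\emptyset$, we have $J(\phi_\Gamma)=0$. Let $\lambda<\lambda'\le\phi_\Gamma$ with $J(\lambda)<\infty$, and let $(S,f)$ be optimal for $J(\lambda)$. By (6.3), $J(\lambda)>0$.

As in [7, proposition 6.3], we move the mark towards its typical value. Put $f_\alpha=(1-\alpha)f+\alpha\nu(\xi_S)$. For small $\alpha>0$ we have $\int f_\alpha\,d\|S\|\le\lambda'$. Convexity gives
$$J(\lambda')\le\mathcal I(S,f_\alpha)\le(1-\alpha)J(\lambda)<J(\lambda).$$

By lemma 2.1 applied to a cone, $\gamma_n$ bounds a deterministic lattice chain with $O(n^k)$ plaquettes. Suppose that $0$ is in the support of $G$. Making all the weights of this chain small shows that $\mathbb P(\phi_n\le\lambda)\ge e^{-O(n^k)}$ for each $\lambda>0$. By (6.1), $J(\lambda)<\infty$. This proves the first point.

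Being non-increasing and right-continuous, $J$ is lower semi-continuous on $[0,\phi_\Gamma]$. So the rate function is good.

**Step 2. Open sets.** Let $\lambda\le\phi_\Gamma$ with $J(\lambda)<\infty$, and let $\varepsilon>0$. We have
$$\mathbb P(|\phi_n-\lambda|<\varepsilon)=\mathbb P(\phi_n<\lambda+\varepsilon)-\mathbb P(\phi_n\le\lambda-\varepsilon).$$
The last term is zero if $\varepsilon>\lambda$. Otherwise $J(\lambda-\varepsilon)>J(\lambda)$, and by (6.1) it is negligible compared with the first. The lower bound follows.

**Step 3. Closed sets.** Let $F\subset[0,\infty)$ be closed. If $\phi_\Gamma\in F$, there is nothing to prove. Otherwise, the part of $F$ above $\phi_\Gamma$ is negligible at speed $n^k$ by (6.2). If the part below $\phi_\Gamma$ is not empty, we apply (6.1) at its largest element, where $J$ attains its minimum over this part. ∎

## 7 The area law

We now prove theorem 1.3. Steps 1 and 2 check (P1), (P2) and (P3) for the gauge theory. For Bernoulli plaquettes these properties are immediate, and step 3 applies with $p_-=p$.

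**Step 1. The random-cluster representation.** We recall the construction of [14, 8, 9]. Put $p=1-e^{-\beta}$. For a set $\omega$ of plaquettes of $\Lambda$, called open, let $H(\omega)$ be the group generated by the cycles $\partial e$, $e\in\omega$. Define a probability measure by
$$\mathbb P_\Lambda(\omega)\propto\Big(\frac p{1-p}\Big)^{\operatorname{card}\omega}\frac1{\operatorname{card}H(\omega)} .$$

The weight of a gauge field $a$ is $\prod_e(1+\frac p{1-p}\mathbf 1_{a(\partial e)=0})$. Expand this product as a sum over $\omega$. Let $N$ be the number of $(k-1)$-cells of $\Lambda$. By orthogonality of characters, the sum of $e^{2i\pi a(\gamma)/q}$ over the fields vanishing on $H(\omega)$ equals $q^N/\operatorname{card}H(\omega)$ if $\gamma\in H(\omega)$, and $0$ otherwise. Therefore
$$\big\langle e^{2i\pi a(\gamma)/q}\big\rangle_\Lambda=\mathbb P_\Lambda(\gamma\in H(\omega)).$$

Given all the other plaquettes, $e$ is open with probability $p/(p+(1-p)j)$, where $j\in\{1,\dots,q\}$ is the order of $\partial e$ modulo $H(\omega\setminus\{e\})$. This probability is non-decreasing in $\omega$. It lies in $[p_-,p]$, where $p_-=p/(p+(1-p)q)$.

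Hence $\mathbb P_\Lambda$ satisfies the FKG inequality, is monotone under conditioning, and is dominated by Bernoulli percolation of parameter $p$. It increases with $\Lambda$, since it is the measure in a larger cube conditioned on the extra plaquettes being closed. Its limit $\mathbb P$ is therefore translation invariant.

The weights $t(e)=\mathbf 1_{e\text{ closed}}$ satisfy (P1) and (P2) under $\mathbb P$. The event $\{T(\gamma)=0\}$ is an increasing union of local events that are increasing in $\omega$. Exchanging the two increasing limits gives
$$W(\gamma)=\mathbb P(T(\gamma)=0).$$

**Step 2. Decoupling.** Let $\Delta_1,\Delta_2$ be sets of $O(n^d)$ plaquettes of $\Lambda$, at distance at least $cn$ from each other. Enumerate $\Delta_2$, take $e\in\Delta_2$, and fix a state $\zeta$ of the plaquettes preceding $e$. Given $\zeta$ and any state of $\Delta_1$, the probability that $e$ is open lies between $u_0$ and $u_1$, its values when $\Delta_1$ is entirely closed and entirely open.

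Condition on $\zeta$ and on $\Delta_1$ being open. Let $\mathcal A$ be the union of the open components meeting $\Delta_1$, and let $\mathcal A^+$ consist of $\mathcal A$ and the plaquettes adjacent to it. There are two cases.

- If $\mathcal A^+$ meets $\Delta_2$, an open path of length of order $n$ starts next to $\Delta_1$ and avoids $\Delta_1\cup\Delta_2$. By domination and subcritical decay, this has probability at most $\delta_n=O(n^de^{-c'n})$.
- Otherwise, we condition on $\mathcal A$. The group $H(\omega)$ is the direct sum of the groups associated with the components of $\omega$. So the plaquettes outside $\mathcal A^+$ are distributed as under $\mathbb P_\Lambda(\cdot\mid\zeta,\ \mathcal A^+\text{ closed})$. By monotonicity, $e$ is then open with probability at most $u_0$.

Thus $u_1\le u_0+\delta_n$. All these conditional probabilities lie in $[p_-,p]$. Multiplying over $e\in\Delta_2$, we find that conditioning on a state of $\Delta_1$ multiplies the probability of any state of $\Delta_2$ by at most
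$$(1+C\delta_n)^{\operatorname{card}\Delta_2}=1+o(1),$$
uniformly in $\Lambda$. Letting $\Lambda\uparrow\mathbb Z^d$ and iterating over the compact sets proves (P3).

**Step 3. From small weight to zero weight.** Set $\sigma(\xi)=\mathcal J_\xi(0)$, so that
$$J(0)=\inf_{S\in\mathcal S(\Gamma)}\int\sigma(\xi_S)\,d\|S\|.$$
By (6.1), $\limsup n^{-k}\log W(\gamma_n)\le-J(0)$. Opening the plaquettes of a filling given by lemma 2.1 shows that
$$W(\gamma_n)\ge p_-^{\,C_0\operatorname{Fill}(\Gamma_n)n^k}.\tag{7.1}$$
The numbers $\operatorname{Fill}(\Gamma_n)$ are bounded, so $J(0)<\infty$. By proposition 6.1, the infimum is attained.

Fix an integer $m$ with $c_3m-c_2>J(0)$, and let $0<\varepsilon<1/2$. Let $E_n$ be the event that $\phi_n\le\varepsilon$ and that every set attached to $\gamma_n$ of weight at most $n^k$ has fewer than $mn^k$ plaquettes. By (6.1) and lemma 3.1,
$$\liminf_{n\to\infty}n^{-k}\log\mathbb P(E_n)\ge-J(0).$$
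An attached set with more than $mn^k$ plaquettes contains one with exactly $mn^k$. So $E_n$ is determined by the finitely many plaquettes that belong to attached sets of size at most $mn^k$. We consider configurations on these plaquettes.

For $\omega\in E_n$, choose a minimal surface by a fixed rule and open its closed plaquettes. There are at most $\varepsilon n^k$ of them. In the resulting configuration $\omega'$, the cycle $\gamma_n$ bounds an open chain, and $\mathbb P(\omega')\ge p_-^{\varepsilon n^k}\mathbb P(\omega)$.

Let $\mathcal A'$ be the union of the open components of $\omega'$ attached to $\gamma_n$. It contains every modified plaquette. Its weight in $\omega$ is at most $\varepsilon n^k$, so it has fewer than $mn^k$ plaquettes. Since $\mathcal A'$ is determined by $\omega'$, the number of preimages of $\omega'$ is at most
$$\sum_{j\le\varepsilon n^k}\binom{mn^k}j\le\exp\big(\varepsilon n^k(1+\log(m/\varepsilon))\big).$$
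Consequently
$$\liminf_{n\to\infty}\frac1{n^k}\log W(\gamma_n)\ge-J(0)-\varepsilon\Big(1+\log\frac m{\varepsilon p_-}\Big).$$
Letting $\varepsilon\to0$ proves the limit in theorem 1.3.

Finally, let $\Gamma=\partial A$ for a unit tile $A$ of direction $\xi$. Comparing (2.6) with (6.1) by means of (3.1) gives $J(0)=\sigma(\xi)$. Proposition 3.3 and (7.1) then yield $c_3\le\sigma(\xi)\le C_0\log(1/p_-)$. ∎
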